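# Capacity loss of group codes for the Gaussian channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group code, in the sense of Slepian, is the orbit of one vector under a finite group of orthogonal matrices. We show that such codes cannot achieve the capacity of the additive white Gaussian noise channel once the signal-to-noise ratio $P$ exceeds an absolute constant. More precisely, the best rate over all finite groups and all initial vectors is $\frac12\log P-\frac12\log\log P+O(1)$. The converse uses the fact that the output of a good code is nearly Gaussian in relative entropy, together with the structure of large finite linear groups. Codes that permute blocks of coordinates attain the bound up to the additive constant.

**Index Terms:** Shannon theory, Gaussian channels, group codes, geometrically uniform codes, output statistics, converse.

## I. Introduction

The additive white Gaussian noise (AWGN) channel turns an input $x\in\mathbb R^n$ into
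$$Y=x+Z,\qquad Z\sim\mathcal N(0,I_n).$$
Under the constraint $\|x\|^2\le nP$ its capacity is $C(P)=\frac12\log(1+P)$. All logarithms are natural.

A *group code* is an orbit $Gv$, where $G\subset O(n)$ is a finite group and $v\in\mathbb R^n$. Under maximum likelihood decoding all its codewords have the same probability of error,
$$P_e(Gv)=\mathbb P\Big[\langle Z,gv-v\rangle>\tfrac12\|gv-v\|^2\text{ for some }g\in G\Big].\tag{1}$$
The fundamental limit for this class is
$$M_{\rm grp}(n,\epsilon,P)=\max\{|Gv|:\ \|v\|^2\le nP,\ P_e(Gv)\le\epsilon\}.$$

Slepian [1] introduced group codes in 1968 as the Euclidean counterpart of linear codes. They include binary linear codes with antipodal signaling, linear codes over $\mathbb Z_q$ with phase modulation, and permutation modulation [2]. Up to translation they are exactly the finite geometrically uniform codes of Forney [3]. Linear codes achieve the capacity of the binary symmetric channel. Lattice codes achieve $C(P)$ [4], but the shaping they need destroys the symmetry. We study the remaining question: can group codes achieve $C(P)$?

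Earlier results restrict the group. Ingemarsson [5] and Loeliger [6] showed that commutative groups give only coded phase modulation, whose rate is at most $\frac14\log P+O(1)$. Como and Fagnani [7] found the capacity of abelian group codes over a fixed symmetric channel. Forney [8] and Interlando, Palazzo and Elia [9] exhibited limitations on the Hamming distance of codes over a fixed nonabelian group. For arbitrary finite groups we know of no earlier upper bound below $C(P)$.

Like the work of Polyanskiy and Wu [10] on peak power, our converse uses an inequality of Polyanskiy and Verdú [11]. For a code with $M$ codewords, power at most $nP$ and maximal error probability $\epsilon<1$, the output induced by a uniform codeword satisfies
$$D(P_Y\|P_Y^*)\le nC(P)-\log M+a\sqrt n,\qquad P_Y^*=\mathcal N(0,(1+P)I_n),\tag{2}$$
with $a=a(\epsilon,P)$. In [10] the left side is split over coordinates, and each term is bounded below by showing that a bounded input cannot imitate a Gaussian. We split it over invariant subspaces, where the constraint on the input comes from the group.

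Finding that constraint takes some group theory. Decomposing a finite linear group along systems of imprimitivity, with alternating groups as the only large pieces, follows Collins [12] and Green [13]. We also use Wielandt's theory of subnormal subgroups [14] and Bochert's classical commutator trick. The principle that very large groups contain elements of small support appears, for permutation groups, in [15].

The outcome is a negative answer. Group codes lose $\frac12\log\log P+O(1)$ nats per channel use.

## II. Main results

For groups with small irreducible constituents, the argument of [10] applies directly and at every $P$. Let
$$u(A)=\inf_{|X_1|\le A}D\big(P_{X_1+Z_1}\,\|\,\mathcal N(0,1+P)\big).$$
By the tail comparison in [10], $u(A)>0$ for every $A$.

**Proposition 1.** *If all real irreducible constituents of $G$ have dimension at most $d$, $\|v\|^2\le nP$ and $P_e(Gv)\le\epsilon<1$, then*
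$$\log|Gv|\le n\Big(C(P)-\tfrac12u(\sqrt{2dP})\Big)+a\sqrt n .$$

*Proof.* Choose an orthonormal basis adapted to the constituents. All codewords have the same energy in a given constituent, and those in which it exceeds $2P$ per dimension have total dimension at most $n/2$. So at least $n/2$ coordinates are bounded by $\sqrt{2dP}$ throughout the code. Since $P_Y^*$ is a product measure, $D(P_Y\|P_Y^*)\ge\frac n2u(\sqrt{2dP})$. Now apply (2). ∎

Proposition 1 gives no gap when $d$ grows with $n$, as it does for the symmetric group. Our main result places no restriction on the group.

**Theorem 2.** *There is an absolute constant $c$ such that, for all $P\ge3$ and $\epsilon\in(0,1)$,*
$$\frac12\log\frac{P}{\log P}-\log4\le\liminf_{n\to\infty}\frac{\log M_{\rm grp}(n,\epsilon,P)}n\le\limsup_{n\to\infty}\frac{\log M_{\rm grp}(n,\epsilon,P)}n\le\frac12\log\frac P{\log P}+c .$$
*In particular, there is an absolute constant $P_0$ such that group codes do not achieve $C(P)$ for any $P\ge P_0$.*

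*Remark 1.* To reach a large rate $R$, group codes need power $\Theta(Re^{2R})$, whereas unrestricted codes need $e^{2R}-1$. The theorem covers all finite geometrically uniform codes, even under a power constraint averaged over the codebook, because moving the centroid to the origin does not increase the average power.

*Remark 2.* The block error criterion matters. Concatenate all $m$ codewords of a good code of length $k$, and let the symmetric group permute these blocks. The rate $\log(m!)/(mk)$ can approach $C(P)$ while the fraction of wrongly decoded blocks vanishes. The loss arises because every block must be decoded correctly.

*Remark 3.* We have not computed $c$ or $P_0$, and we do not decide whether general group codes achieve capacity for $P<P_0$. The converse depends on the classification of finite simple groups through fact (F2) below.

From now on $P\ge3$ and $\epsilon$ are fixed and $n$ is large. Constants in $O(\cdot)$ are absolute. Terms $o(\cdot)$ may depend on $P$ and $\epsilon$, but not on the code. The converse rests on the following statement, proved in Sections III and IV.

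**Proposition 3.** *Let $\|v\|^2=nP$ and $P_e(Gv)\le\epsilon$, and let $X$ be uniform on $Gv$. There is an orthogonal decomposition $\mathbb R^n=W_0\oplus W_1\oplus W_2$ into $G$-invariant subspaces, of dimensions $n_0,n_1,n_2$, such that the projections $X^{(b)},Y^{(b)}$ on $W_b$ satisfy*
$$I(X^{(0)};Y^{(0)})\le\Big(\frac{n_0}4+\frac{n_0+n_1}5\Big)\log P+O(n),\tag{3}$$
$$I(X^{(1)};Y^{(1)})\le\frac{n_1}6\log P+O(n),\tag{4}$$
$$I(X^{(2)};Y^{(2)})\le\frac{n_2}2\log\frac P{\log P}+O(n).\tag{5}$$

*Proof of Theorem 2.* For the converse we may assume $\|v\|^2=nP$, since scaling a code up does not increase its error probability. The measure $P_Y^*$ is a product over the three subspaces. Hence
$$D(P_Y\|P_Y^*)\ge\sum_bD(P_{Y^{(b)}}\|P^*_{Y^{(b)}})=\sum_b\Big(n_bC(P)+\frac{\mathbb E\|X^{(b)}\|^2-n_bP}{2(1+P)}-I(X^{(b)};Y^{(b)})\Big).$$
The middle terms sum to zero. Also $\frac9{20}\log P\le\frac12\log\frac P{\log P}+O(1)$. So (3)–(5) give
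$$D(P_Y\|P_Y^*)\ge nC(P)-\frac n2\log\frac P{\log P}-O(n),$$
and (2) yields the upper bound.

For achievability put $R=\frac12\log\frac P{16\log P}$, and assume $R>0$, since otherwise there is nothing to prove. Let $k=\lceil(\log n)/R\rceil$ and $m=\lfloor n/k\rfloor$. In the ball of radius $\sqrt{kP}$ in $\mathbb R^k$, take a maximal set of points at mutual distances at least $4\sqrt{k\log P}$. Comparing volumes, it has at least $e^{kR}\ge m$ points.

Concatenate $m$ of these points, pad with zeros, and let $\mathrm{Sym}(m)$ permute the blocks. The orbit has $m!=e^{nR(1+o(1))}$ elements. Blockwise decoding succeeds if every noise block has squared norm below $4k\log P$. By the Chernoff bound and $m\le P^{k/2}$, the error probability is at most $m2^{k/2}P^{-k}\le(2/P)^{k/2}\to0$. ∎

## III. Structure of finite orthogonal groups

An irreducible linear group is *primitive* if its representation is not induced from a proper subgroup. By Clifford's theorem its normal subgroups act isotypically, so its abelian normal subgroups are scalar. The *standard* module of $\mathrm{Alt}(m)$ is the sum-zero subspace of $\mathbb C^m$. We use four known facts.

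- **(F1)** (Jordan.) A finite subgroup of $U(d)$ has an abelian normal subgroup whose index is bounded in terms of $d$.
- **(F2)** ([13, Prop. 4.2], based on [12].) For $d$ sufficiently large, a finite primitive subgroup of $U(d)$ whose scalars have index at least $e^{d/\log d}$ has a normal subgroup isomorphic to $\mathrm{Alt}(m)$, with $m=\Omega(d/\log^4d)$.
- **(F3)** (From [16].) For $m\ge9$, the only nontrivial irreducible module of $\mathrm{Alt}(m)$ of dimension less than $m(m-3)/4$ is the standard one.
- **(F4)** ([17].) A primitive permutation group of degree $m$ not containing $\mathrm{Alt}(m)$ has order at most $4^m$.

### A. Trees of subspaces

**Lemma 4.** *There is an absolute constant $c_0\ge4$ with the following property. Every irreducible unitary module $V$ of a finite group $H$ embeds in a unitary module $\hat V$, with $\dim\hat V\le2\dim V-1$, on which $H$ acts through its image in $U(V)$. Moreover, $\hat V$ is the root of an $H$-invariant tree of subspaces, called nodes, such that:*

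1. *each internal node is the orthogonal sum of its children, of which there are at least two, and $H$ is transitive on the nodes of each depth;*
2. *the stabilizer of an internal node permutes its children primitively;*
3. *the stabilizer of a leaf $u$ acts on $u$ as a group whose scalars have index at most $c_0^{\dim u}$.*

*Proof.* Replace $H$ by its image and induct on $d=\dim V$. If the scalars have index at most $c_0^d$, take a single node. Otherwise we embed $V$ in $\mathrm{Ind}_{H_1}^HV_1$, where $H_1$ is a maximal subgroup of index $m$, and $V_1$ is irreducible of dimension $d_1$ with $m(2d_1-1)\le2d-1$. Then $\hat V=\mathrm{Ind}_{H_1}^H\hat V_1$ has the required properties.

If $H$ is imprimitive, $V$ itself is induced from a maximal subgroup and $d=md_1$.

Suppose $H$ is primitive. By (F1), a large $c_0$ forces $d$ to be large. By (F2), $H$ then has a normal subgroup $\mathrm{Alt}(m)$ with $d\le m^{4/3}$. By (F3), $V=W\otimes V_1$, where $W$ is standard and $d_1\le2m^{1/3}$.

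Conjugation gives a homomorphism $\pi:H\to\mathrm{Aut}(\mathrm{Alt}(m))=\mathrm{Sym}(m)$. By Schur's lemma, $h\in H$ acts as $\pi(h)\otimes\rho(h)$ for an irreducible representation $\rho$ that is trivial on $\mathrm{Alt}(m)$. Thus $V\subset\mathbb C^m\otimes V_1$, which is induced from $H_1=\pi^{-1}(\mathrm{Sym}(m-1))$. Since $H=\mathrm{Alt}(m)H_1$, the module $V_1$ is irreducible for $H_1$. Finally, $m(2d_1-1)=2d+2d_1-m\le2d-1$. ∎

Apply Lemma 4 to each summand in an orthogonal decomposition of $\mathbb C^n$ into irreducible $G$-modules. We obtain a forest with at most $4n$ nodes in a unitary module $\mathcal H\supset\mathbb C^n\supset\mathbb R^n$, where $\dim\mathcal H\le2n$.

For a node $u$, let $K_u$ be the subgroup of $G$ that stabilizes every child of every strict ancestor of $u$. Let $K_u^+\lhd K_u$ consist of the elements that also stabilize every child of $u$, or act on $u$ by scalars if $u$ is a leaf. Then $K_{u'}=K_u^+$ for a child $u'$ of $u$, so all these groups are subnormal in $G$.

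Call $u$ *alternating* if it has $m\ge7$ children and its stabilizer induces at least $\mathrm{Alt}(m)$ on them. By (F4) and Lemma 4,
$$\sum_{u\text{ not alternating}}\log|K_u:K_u^+|=O(n).\tag{6}$$

### B. Atoms and their columns

An *atom* is a perfect subnormal subgroup of $G$ with a unique maximal normal subgroup. The quotient by that subgroup is its *head*. The next lemma is essentially due to Wielandt [14].

**Lemma 5.** *Let $K$ be subnormal in $G$ and $N\lhd K$. If $K/N$ is nonabelian simple, exactly one atom lies in $K$ but not in $N$, and its head is $K/N$. In general, the orders of the heads of the atoms lying in $K$ but not in $N$ have product at most $|K:N|$.*

*Proof.* Let $K/N$ be nonabelian simple. A subnormal subgroup of $K$ either lies in $N$ or maps onto $K/N$. Call it *full* in the second case.

Take two chains $K=H_0\rhd H_1\rhd\cdots$ and $K=H_0'\rhd H_1'\rhd\cdots$ of full subgroups. The group $H_{i+1}\cap H'_{j+1}$ contains the commutator of $H_{i+1}\cap H'_j$ and $H_i\cap H'_{j+1}$. By induction on $i+j$, it is full. Hence there is a least full subgroup $T$. It is perfect, and all its proper normal subgroups lie in $N$, so it is an atom with head $K/N$.

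Any atom $T'\subset K$ not contained in $N$ is full, so it contains $T$. Its proper subnormal subgroups lie in its unique maximal normal subgroup $T'\cap N$. Therefore $T'=T$.

For the last claim, refine $K\rhd N$ to a composition series. Assign each atom to the last term containing it and apply the first claim. ∎

Say that an atom $T$ *sits at* $u$ if $T\subset K_u$ and $T\not\subset K_u^+$. The nodes at which $T$ sits are mutually orthogonal. Let $V_T$ be their sum. On a leaf orthogonal to $V_T$, the group $T$ acts by scalars, and hence trivially because it is perfect. So $T$ is the identity on $V_T^\perp$.

At an alternating node, a subnormal subgroup that stabilizes the node induces $1$, $\mathrm{Alt}(m)$ or $\mathrm{Sym}(m)$ on the children. By Lemma 5, at most one atom sits there, and it induces $\mathrm{Alt}(m)$.

Call $T$ *regular* if it sits only at alternating nodes. By Lemma 5 and (6),
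$$\sum_{T\text{ not regular}}\log|\mathrm{head}(T)|=O(n).\tag{7}$$

A regular atom has head $\mathrm{Alt}(m)$ for some $m=m(T)\ge7$. Since $\mathrm{Aut}(\mathrm{Alt}(m))=\mathrm{Sym}(m)$, the children of its nodes can be numbered so that $T$ permutes them identically at every node. The sum $U_i$ of the children numbered $i$ is the $i$-th *column* of $T$. Thus
$$V_T=U_1\oplus\dots\oplus U_m,\qquad k=k(T)=\dim U_i .$$
Each $g\in G$ carries the columns of $T$ to those of $gTg^{-1}$. We write $w_i$ for the component of a vector $w$ in $U_i$.

A *3-cycle* $(i\,j\,t)$ of $T$ is an element of $T$ that maps $U_i\to U_j\to U_t\to U_i$ and is the identity on the orthogonal complement of these three columns.

**Lemma 6.** *A regular atom with $m\ge12k$ has 3-cycles on all triples of distinct indices.*

*Proof.* Let $I$ be a set of $6k$ indices, and let $T_I\subset T$ stabilize every column outside $I$. Then $T_I$ maps onto the simple group $\mathrm{Alt}(I)$. For $j\notin I$, let $N_j$ be the kernel of the action of $T_I$ on $U_j$.

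Suppose $N_j$ maps trivially to $\mathrm{Alt}(I)$. Then $(\mathbb Z/3)^{2k}\subset\mathrm{Alt}(I)$ is a quotient of a finite 3-group in $U(k)$. Such a group is monomial in some basis. Its diagonal part is generated by $k$ elements and has index at most $3^{k/2}$, which bounds the 3-part of $k!$. Its elementary abelian quotients therefore have order at most $3^{3k/2}$, a contradiction.

So every $N_j$ maps onto $\mathrm{Alt}(I)$. Their intersection contains their iterated commutator, so it does too. Hence each even permutation of $I$ is induced by an element of $T$ that is the identity outside the columns in $I$.

Take two such sets with $I\cap I'=\{i\}$, and corresponding elements $x,y$ that send $i$ to $j\neq i$ and to $t\ne i$, respectively. Following each column through the four factors shows that $xyx^{-1}y^{-1}$ is a 3-cycle $(i\,j\,t)$. Conjugation in $T$ gives all other triples. ∎

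For such an atom and $i\ne j$, let $\Gamma_{ij}$ be the set of maps $U_i\to U_j$ obtained by restricting 3-cycles $(i\,j\,t)$. Put $\Gamma_{ii}=\Gamma_{ji}\Gamma_{ij}$ for any $j\ne i$.

**Lemma 7.** *Let $T$ be regular with $m\ge12k$, and fix two indices $p\ne q$.*

*(a) The set $\Gamma_{ii}$ is well defined, and for all indices $\Gamma_{ij}^{-1}=\Gamma_{ji}$ and $\Gamma_{jt}\Gamma_{ij}\subset\Gamma_{it}$.*

*(b) Let $i,j\notin\{p,q\}$ and $h\in\Gamma_{ij}$. Some element of $T$ acts as $h$ on $U_i$, acts as $h^{-1}$ on $U_j$ if $j\neq i$, preserves $U_p\oplus U_q$, and is the identity on the orthogonal complement of these columns.*

*(c) Let $v\in\mathbb R^n$ and $i_0\notin\{p,q\}$. The set $\{hv_i:i\notin\{p,q\},\ h\in\Gamma_{ii_0}\}$ lies in a real affine subspace of $U_{i_0}$ of dimension $\kappa\le\dim_{\mathbb R}(\mathbb R^n\cap V_T)/(m-2)$.*

*Proof.* Conjugating $(i\,j\,t)$ by a 3-cycle that avoids $i$ and $j$ changes $t$ but not the restriction to $U_i$. So the third index can always be prescribed.

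(a) Inverting 3-cycles gives $\Gamma_{ij}^{-1}=\Gamma_{ji}$ for $i\ne j$. For five distinct indices, conjugating $(i\,j\,r)$ by $(j\,t\,r')$ gives a 3-cycle $(i\,t\,r)$ whose restriction to $U_i$ is the composition of the two restrictions. This proves the inclusion for distinct $i,j,t$.

For $h\in\Gamma_{ij}$, $h'\in\Gamma_{ji}$ and $f\in\Gamma_{jj'}$ we have $h'h=(h'f^{-1})(fh)$. Hence $\Gamma_{ii}$ does not depend on $j$. The remaining cases follow by factoring elements of $\Gamma_{ii}$ through a new index.

(b) If $i\ne j$, let $\tau_1=(i\,j\,p)$ extend $h$, and let $f$ be its restriction to $U_j$. Let $\tau_2=(p\,i\,q)$ extend $h^{-1}f^{-1}$. If $i=j$, write $h=h_2h_1$ with $h_1\in\Gamma_{ip}$ and $h_2\in\Gamma_{pi}$, and extend these by $\tau_1=(i\,p\,q)$ and $\tau_2=(p\,i\,q)$. In both cases $\tau_2\tau_1$ is the required element.

(c) For $i\notin\{p,q\}$ define the real vector space
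$$L_i=\{w_i:\ w\in\mathbb R^n\cap(U_i\oplus U_p\oplus U_q)\}.$$
Elements of $G$ preserve $\mathbb R^n$. Using 3-cycles that avoid $p$ and $q$, we get $hL_i=L_j$ for all $h\in\Gamma_{ij}$. So the spaces $L_i$ have a common dimension $\kappa$. Lifts of bases of all the $L_i$ are linearly independent, which gives $(m-2)\kappa\le\dim_{\mathbb R}(\mathbb R^n\cap V_T)$.

If $\tau=(p\,i\,q)$ extends $f\in\Gamma_{pi}$, the vector $\tau v-v$ shows that $fv_p-v_i\in L_i$. Fix $f_0\in\Gamma_{pi_0}$ and take $f=h^{-1}f_0$. Then $hv_i-f_0v_p=h(v_i-fv_p)\in L_{i_0}$. ∎

### C. The three subspaces

Put $\ell=\log n$. Call a regular atom

- *large* if $m\ge\ell^2$ and $k\le10\log m/\log P$;
- *small* if $12k\le m<\ell^2$ and $k\le\sqrt\ell$.

For large $n$, a large atom also satisfies $m\ge12k$ and $k<\ell^2$.

We claim that distinct regular atoms with $k<\ell^2\le m$ have orthogonal spaces $V_T$. Otherwise a node of one, say $T'$, lies strictly below a node of the other, $T$. This gives $k(T)\ge m(T')$, which is impossible.

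A tree has *type 2* if a large atom sits in it. It has *type 1* if it is not of type 2 and a small atom sits in it. Otherwise it has *type 0*. Let $\mathcal H_b$ be the sum of the roots of type $b$. By transitivity on each depth, $\mathcal H_2$ is the orthogonal sum of the spaces $V_T$ of the large atoms.

The large atoms generate a normal subgroup of $G$. It acts nontrivially on an irreducible summand of $\mathbb C^n$ exactly when the tree of that summand has type 2, and it then fixes no nonzero vector of the summand. The same holds for the large and small atoms together, with types 1 and 2. Fixed spaces of real groups are defined over $\mathbb R$. Hence the spaces $W_b=\mathbb R^n\cap\mathcal H_b$ decompose $\mathbb R^n$, and $\dim\mathcal H_b\le2n_b$. These are the subspaces in Proposition 3.

**Lemma 8.** *There is a subgroup $B\subset G$ whose image in $O(W_0)$ is abelian and which satisfies*
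$$\log|G:B|\le\frac{n_0+n_1}5\log P+O(n).$$

*Proof.* List the nodes of the type 0 trees as $u_1,u_2,\dots$, with parents before children. Put $B_0=G$ and $B_t=B_{t-1}\cap K^+_{u_t}$. Then $B_{t-1}\subset K_{u_t}$ and $B_t\lhd B_{t-1}$. The last group $B$ acts by scalars on each leaf in $\mathcal H_0$, so its image in $O(W_0)$ is abelian.

By (6), the steps at non-alternating nodes contribute $O(n)$ to $\log|G:B|$. At a nontrivial alternating step, Lemma 5 gives an atom $T$ that lies in $B_{t-1}$ but not in $B_t$, with $|B_{t-1}:B_t|\le2|\mathrm{head}(T)|$. Different steps give different atoms. These atoms sit in type 0 trees, so none is large or small. By (7), it remains to bound
$$\sum_Tm\log m=\sum_T\frac{\log m}k\dim V_T$$
over the regular atoms that are neither large nor small.

Atoms with $k<\ell^2\le m$ have $\log m/k<\frac1{10}\log P$. Their spaces are orthogonal to each other and to $\mathcal H_2$. They contribute at most $\frac15(n_0+n_1)\log P$.

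For the others it suffices to show that, along each path from a root to a leaf, the ratios $\log m/k$ of the atoms sitting on the path sum to $O(1)$. Number the alternating nodes of the path $j=0,1,\dots$ from the bottom. An atom at node $j$ has $k\ge2^j$, and it falls under one of three cases.

- If $k\ge\ell^2$, its ratio is at most $\log(2n)/\max(\ell^2,2^j)$.
- If $m<\ell^2$ and $k>\sqrt\ell$, its ratio is at most $2\log\ell/\max(\sqrt\ell,2^j)$.
- If $m<12k$, its ratio is at most $2^{-j}\log(12\cdot2^j)$.

The first two bounds sum over $j$ to $o(1)$, and the third to $O(1)$. ∎

## IV. Output of a group code

We now prove Proposition 3. Each of its bounds follows by covering the possible inputs.

**Lemma 9.** *Suppose $\|X\|^2\le nP$, and $X$ is always within distance $r$ of one of $N$ given real affine subspaces of dimension at most $d$. Then*
$$I(X;X+Z)\le\log N+\frac d2\log P+\frac{n+r^2}2 .$$

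*Proof.* Revealing the subspace costs at most $\log N$. The component of $X$ along it contributes at most $\frac d2\log(1+nP/d)\le\frac d2\log P+\frac n2$. The orthogonal component is within $r$ of a constant, so it contributes at most $r^2/2$. ∎

We regard $\mathcal H$ as a real Euclidean space. A covering of $X^{(b)}$ by affine subspaces of $\mathcal H$ projects to a covering in $W_b$. We also extend $Z$ to a standard Gaussian vector in $\mathcal H$. This does not change (1), because $gv-v\in\mathbb R^n$.

### A. Proof of (3)

The abelian image of $B$ splits $W_0$ into invariant lines and $\nu\le n_0/2$ invariant planes. The $B$-orbit of the projection of $v$ lies in a product of two-point sets and circles, with radii satisfying $\sum_t\rho_t^2\le nP$.

Cover each circle to within distance 1 by at most $1+2\pi\rho_t$ points. By concavity,
$$\sum_t\log(1+2\pi\rho_t)\le\frac\nu2\log\Big(2+\frac{8\pi^2nP}\nu\Big)\le\frac{n_0}4\log P+O(n).$$
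The $G$-orbit is a union of at most $|G:B|$ isometric copies of the $B$-orbit. Lemmas 8 and 9, with $d=0$ and $r^2\le n$, give (3).

### B. Proof of (4)

We show that reliable decoding forces most 3-cycles of small atoms to fix $v$.

Call a column of a small atom *heavy* if the energy of $v$ in it exceeds $\ell^{2/3}$. Consider the 3-cycles $\tau$ of small atoms that involve no heavy column and have $\tau v\ne v$. Choose a maximal family of them whose sums of three columns are mutually orthogonal.

Each member has $\|\tau v-v\|^2\le12\ell^{2/3}$. It therefore causes the event in (1) with probability at least $n^{-o(1)}$, independently of the other members. Since $P_e\le\epsilon<1$, the family has at most $\sqrt n$ members.

Call a column of a small atom *bad* if it is heavy or shares a leaf with a column used by the family. Call it *good* otherwise. By maximality, every 3-cycle on three good columns fixes $v$.

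Each leaf lies in $O(\log\ell)$ columns of small atoms, because $2^j\le k\le\sqrt\ell$ in the numbering of Lemma 8. Hence the dimensions of the bad columns sum to at most
$$\sqrt\ell\cdot O(\log\ell)\cdot\big(nP\ell^{-2/3}+3\sqrt{\ell n}\big)=o(n).$$

Let $F\subset\mathcal H_1$ be the space fixed by all 3-cycles on good columns. It contains the projection of $v$. In each type 1 tree choose one depth at which small atoms sit, and consider a node $u$ at that depth.

If the atom at $u$ has at least three good columns, the component in $u$ of a vector of $F$ is determined by its components in one good child and in the bad children. Otherwise the bad children make up at least half of $u$. Since $m\ge12$,
$$\dim_{\mathbb C}F\le\tfrac1{12}\dim\mathcal H_1+o(n),\qquad\text{so}\qquad\dim_{\mathbb R}F\le\tfrac13n_1+o(n).$$

The space $gF$ is determined by the image under $g$ of the set of bad columns, and thus by a set of nodes. So $X^{(1)}$ lies in one of at most $2^{4n}$ such spaces. Lemma 9 gives (4).

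### C. Proof of (5)

Let $T$ be large, and let $e_T$ be the energy of $v$ in $V_T$. Call $T$ *hot* if $e_T>m^{1.1}$. A hot atom has $\dim V_T=mk\le e_Tk\,m^{-0.1}$, with $k\le10\log m$ and $m\ge\ell^2$. So the hot atoms have total dimension $o(n)$.

For a large atom that is not hot, let $U_p,U_q$ be the two columns of least energy, so that $\|v_p\|^2+\|v_q\|^2\le2m^{0.1}$. Put $s=\frac12\sqrt{\log m}$. A *move* is a triple $(i,j,h)$ with
$$i,j\notin\{p,q\},\qquad h\in\Gamma_{ij},\qquad1\le\|hv_i-v_j\|\le s .$$

*Step 1: there are fewer than $\sqrt m$ moves on pairwise disjoint index sets.* Suppose there are at least $\sqrt m$. The element given by Lemma 7(b) for move $\alpha$ changes $v$, outside $U_p\oplus U_q$, by a vector $\Delta_\alpha$ with $1\le\|\Delta_\alpha\|\le\sqrt2s$. These vectors are mutually orthogonal. Let $J$ be the set of moves with
$$\langle Z,\Delta_\alpha\rangle-\tfrac12\|\Delta_\alpha\|^2\ge1 .$$
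The moves belong to $J$ independently, each with probability at least $\mathbb P[\mathcal N(0,1)\ge s/\sqrt2+1]\ge m^{-0.1}$. So $|J|\ge\frac12m^{0.4}$ with probability tending to one.

Let $g$ be the product of the elements for the moves in $J$. Then $gv-v=\sum_{\alpha\in J}\Delta_\alpha+\Delta'$, where $\Delta'\in U_p\oplus U_q$ and $\|\Delta'\|^2\le8m^{0.1}$. If $Z'$ is the component of $Z$ in $U_p\oplus U_q$, then
$$\langle Z,gv-v\rangle-\tfrac12\|gv-v\|^2\ge|J|-\tfrac12\|Z'\|^2-8m^{0.1}.$$
Since $\mathbb E\|Z'\|^2=4k=O(\log m)$, the right side is positive with probability tending to one. This holds uniformly, because $m\ge\ell^2$, and it contradicts $P_e\le\epsilon$.

*Step 2: the columns form a packing.* Call $p$, $q$ and the indices in a maximal disjoint family of moves *exceptional*. There are at most $2\sqrt m+2$ of them, so the exceptional columns of all these atoms have total dimension $o(n)$.

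Fix a non-exceptional index $i_0$ and let
$$\Omega_T=\{hv_i:\ i\text{ non-exceptional},\ h\in\Gamma_{ii_0}\}.$$
By Lemma 7(a) and maximality, no two points of $\Omega_T$ are at a distance in $[1,s]$. Since $s>2$, the set splits into clusters of diameter less than 1, at mutual distances greater than $s$. Let $\Omega_T'$ consist of one point of least norm from each cluster.

By Lemma 7(c), $\Omega'_T$ lies in a real affine subspace of dimension $\kappa_T\le2k$, and
$$\sum_T(m(T)-2)\kappa_T\le n_2 .\tag{8}$$
We claim that
$$\sum_{\omega\in\Omega_T'}e^{-\|\omega\|^2/P}\le\Big(\frac{700P}{\log P}\Big)^{\kappa_T/2}.\tag{9}$$
This is clear if $\kappa=\kappa_T$ is zero. Otherwise put $r^2=\kappa\log P/320$. Because $T$ is large, $r\le s/2$. So the balls of radius $r$ around the points of $\Omega_T'$, taken inside the affine subspace, are disjoint.

Each ball contains a cube of volume $(\log P/80)^{\kappa/2}$. By Jensen's inequality, the average of $e^{-\|x\|^2/P}$ over the ball around $\omega$ is at least $e^{-(\|\omega\|^2+r^2)/P}$. The integral of $e^{-\|x\|^2/P}$ over the affine subspace is at most $(\pi P)^{\kappa/2}$. Now (9) follows from $r^2/P\le\kappa/2$ and $80\pi e<700$.

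*Step 3: covering the code.* For $g\in G$, record the permutation $T\mapsto gTg^{-1}$ of the large atoms. For each large $T$ that is not hot, also record:

- the set of images under $g$ of its exceptional columns;
- the column $gU_{i_0}$;
- a map $A_T$, from a fixed net, that is within $P^{-1/2}$ in operator norm of $g:U_{i_0}\to gU_{i_0}$.

There are at most $2n/\ell^2$ large atoms, so the permutation takes $e^{o(n)}$ values. Each net needs at most $(1+2\sqrt P)^{2k^2}=e^{o(m)}$ points, and $\sum_Tm(T)\le2n$. Altogether there are $e^{O(n)}$ records.

For every large atom and every ordered pair of its columns, fix in advance one map from the corresponding set $\Gamma$. Let $i$ be a non-exceptional index of $T$, and let $f:gU_{i_0}\to gU_i$ be the fixed map for $gTg^{-1}$. Conjugation by $g$ carries 3-cycles to 3-cycles, so $h=g^{-1}f^{-1}g|_{U_i}$ belongs to $\Gamma_{ii_0}$. The component of $gv$ in the column $gU_i$ is
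$$gv_i=fg(hv_i).$$
Label this column by the point $\omega\in\Omega_T'$ in the cluster of $hv_i$. Then
$$\|\omega\|\le\|v_i\|,\qquad\|gv_i-fA_T\omega\|\le1+\|v_i\|/\sqrt P .$$

The squares of these errors sum to at most $6n$. The columns not accounted for, namely the exceptional ones and those of hot atoms, have total dimension $o(n)$. So the record and the labels determine an affine subspace of dimension $o(n)$ that passes within $\sqrt{6n}$ of the projection of $gv$ on $W_2$.

The labels satisfy $\sum\|\omega\|^2\le nP$, and each $T$ has at most $m(T)-2$ of them. By (8) and (9), the number of label sequences for a given record is at most
$$e^n\prod_T\Big(\frac{700P}{\log P}\Big)^{(m(T)-2)\kappa_T/2}\le e^n\Big(\frac{700P}{\log P}\Big)^{n_2/2}.$$
Lemma 9 gives (5). This completes the proof of Proposition 3, and hence of Theorem 2. ∎

## References

[1] D. Slepian, "Group codes for the Gaussian channel," *Bell Syst. Tech. J.*, vol. 47, 1968.

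[2] D. Slepian, "Permutation modulation," *Proc. IEEE*, vol. 53, 1965.

[3] G. D. Forney, Jr., "Geometrically uniform codes," *IEEE Trans. Inf. Theory*, vol. 37, 1991.

[4] U. Erez and R. Zamir, "Achieving ½ log(1+SNR) on the AWGN channel with lattice encoding and decoding," *IEEE Trans. Inf. Theory*, vol. 50, 2004.

[5] I. Ingemarsson, "Commutative group codes for the Gaussian channel," *IEEE Trans. Inf. Theory*, vol. 19, 1973.

[6] H.-A. Loeliger, "Signal sets matched to groups," *IEEE Trans. Inf. Theory*, vol. 37, 1991.

[7] G. Como and F. Fagnani, "The capacity of finite Abelian group codes over symmetric memoryless channels," *IEEE Trans. Inf. Theory*, vol. 55, 2009.

[8] G. D. Forney, Jr., "On the Hamming distance properties of group codes," *IEEE Trans. Inf. Theory*, vol. 38, 1992.

[9] J. C. Interlando, R. Palazzo, Jr., and M. Elia, "Group block codes over nonabelian groups are asymptotically bad," *IEEE Trans. Inf. Theory*, vol. 42, 1996.

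[10] Y. Polyanskiy and Y. Wu, "Peak-to-average power ratio of good codes for Gaussian channel," arXiv:1302.0084, 2013.

[11] Y. Polyanskiy and S. Verdú, "Empirical distribution of good channel codes with nonvanishing error probability," *IEEE Trans. Inf. Theory*, vol. 60, 2014.

[12] M. J. Collins, "Bounds for finite primitive complex linear groups," *J. Algebra*, vol. 319, 2008.

[13] B. Green, "On the width of transitive sets: Bounds on matrix coefficients of finite groups," *Duke Math. J.*, vol. 169, 2020.

[14] H. Wielandt, "Eine Verallgemeinerung der invarianten Untergruppen," *Math. Z.*, vol. 45, 1939.

[15] J. Kempe, L. Pyber, and A. Shalev, "Permutation groups, minimal degrees and quantum computing," *Groups Geom. Dyn.*, vol. 1, 2007.

[16] R. Rasala, "On the minimal degrees of characters of $S_n$," *J. Algebra*, vol. 45, 1977.

[17] C. E. Praeger and J. Saxl, "On the orders of primitive permutation groups," *Bull. London Math. Soc.*, vol. 12, 1980.
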